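\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\ee}{\mathrm e}
\newcommand{\be}{\boldsymbol e}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Positive monomer correlations at all odd sites in $d\ge3$\\ and the high-dimensional phase boundary of lattice permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the monomer-monomer correlation of the dimer model on the torus of dimension $d\ge3$ is bounded away from zero at every odd site. At large distance it approaches its spatial average, which we compute to third order in $1/d$. We then consider lattice permutations with $N$ colours and monomer activity $\rho$. Their two-point function is uniformly positive at all odd sites if $\rho+N/2\le 2d-C\sqrt d$, and decays exponentially if $\rho+N/2>2d-1$. This locates the phase boundary to leading order in $d$. Long-range order was known for $\rho=0$ and $N=O(\sqrt d)$. We also show that for $N=1,2$ order survives at small positive activity in every dimension $d\ge3$. The proofs use Gaussian domination with arbitrary insertions and an infrared bound at a fixed value of the order parameter.
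\end{abstract}

\section{Introduction}
The dimer model is the uniform measure on the perfect matchings of a graph. Lattice permutations are systems of disjoint directed loops, double edges and monomers, with weight $N/2$ per loop or double edge and weight $\rho$ per monomer. When $N=2$ and $\rho=0$, their two-point function is the monomer-monomer correlation of the dimer model.

Huse, Krauth, Moessner and Sondhi \cite{Huse} predicted that in three dimensions this correlation tends to a positive constant, with a correction inversely proportional to the distance. Taggi \cite{T} proved that on a torus of side $L$ and dimension $d\ge3$ it is positive on average, and also at the odd sites of the coordinate axes up to distance $cL$. His lower bound is $\frac1{2d}(1-O(d^{-1/2}))$. He proved the same positivity for lattice permutations with $\rho=0$ and $N$ up to about $\sqrt{8d}$. We always refer to the corrected version of \cite{T}.

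Earlier, in the language of lattice gauge theory, Salmhofer and Seiler \cite{SS} had used infrared bounds to prove symmetry breaking for monomer-dimer systems in $d\ge4$, and had shown that mean-field theory is exact as $d\to\infty$. Quitmann and Taggi \cite{QT} proved that double-dimer loops are macroscopic. Klippel, Taggi and Wu \cite{KTW} recently treated the case $N=2$ with general jump weights. Their theorem for bipartite weights again gives positivity on average and along an axis. They obtain order at positive activity for suitable weights, but the Fourier criterion they state for this is not met by nearest-neighbour jumps. In the opposite direction, decay is known for large $\rho$ \cite{Betz} and, in a related model, for large $N$ \cite{CPS}. For $N=2$, order is excluded in \cite{KTW} when $\rho>2d$.

We improve the main theorems of \cite{T} in four ways.
\begin{enumerate}
\item Positivity holds at all odd sites, in every dimension $d\ge3$. The correlation at $x$ differs from its average by $O(\log|x|/|x|)$.
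\item The admissible number of colours grows from about $\sqrt{8d}$ to $4d-O(\sqrt d)$, and the constant $4$ is optimal. More generally, the phase boundary is $\rho+N/2=2d-O(\sqrt d)$.
\item For every $d$ and $N$ covered by \cite{T}, order persists at small $\rho>0$. A critical activity equal to zero was left as a possibility there.
\item The average dimer correlation is $\frac1{2d}-\frac1{(2d)^2}-\frac1{(2d)^3}+o(d^{-3})$.
\end{enumerate}
We do not prove that the average converges as $L\to\infty$ at fixed $d$, and we do not obtain the expected rate $|x|^{2-d}$.

\section{Definitions and main results}
Throughout, $d\ge3$, $L\ge4$ is even, and $\T_L=\Z^d/L\Z^d$ is the nearest-neighbour torus with origin $o$. Coordinates are taken in $(-L/2,L/2]$, and $|x|$ is the supremum norm. A site is even or odd according to the sum of its coordinates. We write $(-1)^x$ for the corresponding sign and $\T_L^o$ for the set of odd sites. The constants $c,C,C_0$ are positive and absolute, while $c_d,C_d$ may depend on $d$.

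\paragraph{The dimer model.}
For $x\in\T_L^o$, let $\Xi_L(x)$ be the number of perfect matchings of $\T_L\setminus\{o,x\}$ divided by the number of perfect matchings of $\T_L$. Let $\overline\Xi_L$ be its average over $\T_L^o$.

\begin{theorem}\label{thm:dimer}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] For every $L$ and every $x\in\T_L^o$,
\[
\Xi_L(x)\ge c_d,\qquad |\Xi_L(x)-\overline\Xi_L|\le C_d\frac{\log(1+|x|)}{|x|}.
\]
\item[(ii)] For all $L\ge L_0(d)$ and all $x\in\T_L^o$ not adjacent to $o$,
\[
\Big|\overline\Xi_L-\frac1{2d}+\frac1{(2d)^2}+\frac1{(2d)^3}\Big|\le\frac C{d^{10/3}},\qquad
\Big|\Xi_L(x)-\frac1{2d}+\frac1{(2d)^2}\Big|\le\frac C{d^3}.
\]
\end{enumerate}
\end{theorem}

\paragraph{Lattice permutations.}
Fix an integer $N\ge1$ and $\rho\ge0$. A \emph{closed configuration} is a partition of $\T_L$ into monomers (single sites), double edges (pairs of neighbours) and directed self-avoiding loops of length at least four. Its weight is the product of a factor $\rho$ for each monomer and a factor $N/2$ for each double edge or loop. Let $Z$ be the total weight.

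An \emph{open configuration} has one further part, of weight one: a self-avoiding walk from $o$ to a site $X$. The walk is a single site if $X=o$. Let $Z(x)$ be the total weight of the open configurations with $X=x$, and let $\mathbb P_{L,N,\rho}$ be the probability measure on open configurations proportional to the weight.

Let $r_d$ be the expected number of returns of simple random walk on $\Z^d$, and put $h_d=r_d+\sqrt{r_d(1+r_d)}$. Let $\mathcal O_d$ be the set of pairs $(N,\rho)$ which satisfy at least one of the conditions
\begin{equation}\label{eq:region}
\text{(a) }\ \rho+\frac N2\le2d-C_0\sqrt d,\qquad
\text{(b) }\ \frac{Nh_d}2+\frac{2\rho}d<1,\qquad
\text{(c) }\ d=3,\ N=2,\ \rho\le\frac1{20}.
\end{equation}
The constant $C_0$ is fixed in Section \ref{sec:high}. We do not optimise it, so (a) is a statement about high dimensions. At $\rho=0$, conditions (b) and (c) give exactly the values of $N$ treated in \cite{T}. These include $N=1,2$ for all $d\ge3$.

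\begin{theorem}\label{thm:target}
Let $(N,\rho)\in\mathcal O_d$. Under $\mathbb P_{L,N,\rho}$, the law of $X$ is within total variation distance $C(d,N,\rho)L^{-1}\log L$ of a mixture of the uniform laws on the two sublattices. If $\rho=0$, this mixture is the uniform law on $\T_L^o$.
\end{theorem}

\paragraph{Uniform positivity and the phase boundary.}
The two-point function is $\G_L(x)=Z(x)/Z$. Let $\overline\G_L(x)$ be its average over the sublattice which contains $x$, and let $A_L$ be its average over $\T_L^o$.

\begin{theorem}\label{thm:main}
Let $d\ge3$, $N\ge1$ and $\rho\ge0$.
\begin{enumerate}
\item[(i)] If $(N,\rho)\in\mathcal O_d$, then $\inf_L\min_{x\in\T_L^o}\G_L(x)>0$.
\item[(ii)] If $\rho+N/2>2d-1$, then $\sup_L\sum_x t^{|x|}\G_L(x)<\infty$ for some $t>1$.
\item[(iii)] In all cases, $|\G_L(x)-\overline\G_L(x)|\le C_d\log(1+|x|)/|x|$ for every $L$ and every $x\ne o$.
\end{enumerate}
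\end{theorem}

In particular, the fully packed model is ordered for $N\le4d-2C_0\sqrt d$, and its two-point function decays exponentially for $N\ge4d-1$.

\section{Proof description}
The argument of \cite{T} compares $\G_L(\be_1)$, which equals $1/(dN)$ at $\rho=0$, with an error of order $d^{-3/2}$ coming from the infrared bound. This restricts it to $N=O(\sqrt d)$. To go further we control correlations of more than two points.

\subsection{Part I: Gaussian domination with insertions}
In Section \ref{sec:key} we write both models in terms of commuting nilpotent variables. This is an algebraic form of the complex spin representations of \cite{SS,TW}. Our Key Inequality, Theorem \ref{thm:key}, combines Gaussian domination \cite{FSS} with the chessboard estimate \cite{FILS}, and is proved by the method of those papers. It allows complex sources and arbitrary insertions. It applies simultaneously to the field which creates walks and to the field which deletes sites. As a result, inside any correlation function, the average of a field over the neighbours of a site can be replaced by its sublattice average at a controlled cost.

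\subsection{Part II: Infrared bounds and long-range order}
Section \ref{sec:ir} first proves a two-sided infrared bound, which gives $\liminf A_L>0$ in cases (b) and (c). It then uses the transfer matrix of \cite[Section 5.2]{T} to pass from averages to single sites. Finally, it shows that the infrared bound remains true after conditioning on the sublattice average of a field. The use of infrared bounds in individual phases to justify mean-field theory goes back to Biskup and Chayes \cite{BC}. Our variables are not random variables, so the conditioning has to be constructed from reflection positivity.

Section \ref{sec:proofs} contains the applications. In case (a) we suppose that $A_L\to0$ along a sequence, and show that monomers and double edges then cannot fill the lattice. The remaining sites lie on loops. Cutting these loops open makes the two-point function at three steps from the origin larger than the infrared bound allows. For dimers, a sum rule shows that the conditioned infrared bound is nearly an equality, and this gives the expansion in $1/d$.

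\subsection{The dimer model: proof of Theorem \ref{thm:dimer}(i)}
Superposing two matchings shows that $\Xi_L=\G_L$ on $\T_L^o$ when $(N,\rho)=(2,0)$; see \cite[Section 3.3]{T}. This pair belongs to $\mathcal O_d$, because $h_d<1$ for $d\ge4$ \cite[Section 5.1]{T}. The claim thus follows from Theorem \ref{thm:main}(i) and (iii). \qed

\section*{Notation}
\begin{center}
\begin{tabular}{ll}
$V,\ s,\ w,\ r$ & $L^d,\ 1/(2d),\ N/2,\ r_d$\\
$\hat f(k)$, $p$ & $\sum_x\ee^{-ik\cdot x}f(x)$, and the mode $(\pi,\dots,\pi)$\\
$D(k)$ & $d^{-1}\sum_j\cos k_j$\\
$\Delta$ & the lattice Laplacian; $-\Delta$ has symbol $(1-D)/s$\\
$\sum_k'$ & sum over the dual torus without the modes $o$ and $p$\\
$\int$ & normalised integral over $[-\pi,\pi]^d$, unless a measure is shown
\end{tabular}
\end{center}
We have $\int(1\pm D)^{-1}=\int(1-D^2)^{-1}=1+r$. Since $d\ge3$, the sums $V^{-1}\sum_k'f/(1-|D|)$ converge to $\int f/(1-|D|)$ for continuous $f$. In the Appendix we recall that, for each $n\ge1$,
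\begin{equation}\label{eq:rw}
I_n:=\int\frac{D^{2n}}{1-D^2}\le C(n)\,s^n,\qquad r=I_1=s+3s^2+O(s^3).
\end{equation}

\section{The Key Inequality}\label{sec:key}
\subsection{Algebraic representation}
For lattice permutations, consider the commutative complex algebra with basis $1,\phi^{(1)},\dots,\phi^{(N)},\psi$, and the linear form $\sigma$, defined by
\[
\phi^{(a)}\phi^{(a')}=\delta_{aa'}\psi,\quad \phi^{(a)}\psi=\psi^2=0,\qquad
\sigma(1)=\rho,\quad\sigma(\phi^{(a)})=0,\quad\sigma(\psi)=1.
\]
We declare the basis $(u_i)=(1,\phi^{(1)},\dots,\phi^{(N)},\sqrt w\,\psi)$ to be orthonormal. The \emph{fields} of this model are $\phi=\phi^{(1)}$ and $\chi=\sqrt{w-1/2}\,\psi$. For dimers, take instead the orthonormal basis $(u_i)=(1,\xi)$, with $\xi^2=0$, $\sigma(1)=0$ and $\sigma(\xi)=1$. The only field is then $\xi$. The letter $\eta$ denotes any field.

Take one copy of the algebra at each site. The weight of an edge $e=\{x,y\}$ is $B_e=\sum_i(u_i)_x(u_i)_y$. In the two models it factorises as
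\begin{equation}\label{eq:factor}
B_e=\ee^{\phi_x\phi_y}\,\ee^{\chi_x\chi_y}\Big(1+\sum_{a\ge2}\phi^{(a)}_x\phi^{(a)}_y\Big)
\qquad\text{and}\qquad B_e=\ee^{\xi_x\xi_y}.
\end{equation}
It is invertible, since $B_e-1$ is nilpotent. Applying $\sigma$ at every site, define
\[
\av F=\frac{\sigma(F\prod_eB_e)}{\sigma(\prod_eB_e)}.
\]
For dimers, the denominator counts perfect matchings, and $\av{\xi_o\xi_x}=\Xi_L(x)$. For permutations, a term of the expansion survives only if each site receives nothing, one factor $\psi$, or two factors $\phi^{(a)}$ of the same colour. An undirected loop gets weight $N$, which is $w$ per orientation. Hence the denominator is $Z$, and $\av{\phi_o\phi_x}=\G_L(x)$ for all $x$. Inserting $\psi_x$ deletes the site $x$.

A \emph{monomial} is a product of variables $\phi^{(a)}_x$, $\psi_x$ or $\xi_x$ at distinct sites. Monomials have non-negative expectation. Put
\[
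\Phi_x=\sum_{y\sim x}\phi_y,\qquad R_x=\rho+w\sum_{y\sim x}\psi_y.
\]
Applying $\sigma$ at $x$ to $\prod_{e\ni x}B_e$ gives $\rho+\frac12\sum_a(\sum_{y\sim x}\phi^{(a)}_y)^2$. This is $R_x$ plus a sum of monomials. Applying it to $\psi_x\prod_{e\ni x}B_e$ gives $1$. Using colour symmetry for the first statement, we obtain
\begin{equation}\label{eq:SD}
1=\rho\av{\psi_o}+w\av{\psi_o\Phi_o^2},\qquad
\av F\ge\av{F\psi_xR_x}\quad\text{if $F$ has non-negative coefficients.}
\end{equation}
In the inequality, monomials of $F$ which involve $x$ contribute zero on the right.

Let $\Theta$ be the reflection in a plane which bisects edges, extended antilinearly. Expanding $B_e$ on the bisected edges writes $\av{F\,\Theta F}$ as a sum of squared moduli. This gives \emph{reflection positivity}: $\av{F\,\Theta F}\ge0$ whenever $F$ involves only one half of the torus.

\subsection{Chessboard estimate}
Let $I$ be a finite set of labels. Place at each site a real symmetric function $T_x$ on $I^{2d}$, and on each edge, arbitrarily oriented, a complex $I\times I$ matrix $U_e$. Label every half-edge, multiply the corresponding entries of all the $T_x$ and $U_e$, and sum over the labels. Call the result $\mathcal Z$. Write $\mathcal Z(T)$ for its value when all $T_x$ equal $T$ and all $U_e$ are the identity.

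\begin{lemma}\label{lem:chess}
If every $U_e$ has operator norm at most one, then $|\mathcal Z|\le\prod_x\mathcal Z(T_x)^{1/V}$.
\end{lemma}
\begin{proof}
Slice the torus in the first direction. Then $\mathcal Z=\operatorname{Tr}\prod_{t=1}^LW_tS_t$. Here $W_t$ is obtained by summing over the labels inside layer $t$, and the contraction $S_t$ is a tensor product of matrices $U_e$ or their transposes. H\"older's inequality for traces gives
\[
|\mathcal Z|\le\prod_t\big(\operatorname{Tr}(W_tW_t^*)^{L/2}\big)^{1/L}.
\]
The matrix $W_t$ is symmetric, so $W_t^*=\overline{W_t}$. Each trace on the right is therefore a sum of the same kind as $\mathcal Z$. Its site functions are those of layer $t$, repeated in the first direction. Its edges in that direction carry the identity, and its other edges carry the matrices of layer $t$ or their conjugates. Now repeat the argument in the remaining directions.
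\end{proof}

For permutations, take $T_x(i_1,\dots,i_{2d})=\sigma(u_{i_1}\cdots u_{i_{2d}})$, so that $\mathcal Z(T_x)=Z$. Let each $U_e$ be the orthogonal projection onto $1+a_1\phi+a_2\sqrt w\,\psi$, where $a_1,a_2\ge0$. The sum $\mathcal Z$ factorises over the sites, and the lemma gives
\[
Z^{1/V}\ge\big(\rho+d(2d-1)a_1^2+2da_2\sqrt w\big)\,\ee^{-d(a_1^2+a_2^2)}.
\]
Choose first $a_1^2=1/d$, $a_2=0$, and then $a_1^2=(2d-\rho-w)/(2d^2)$, $a_2=s\sqrt w$. We get
\begin{equation}\label{eq:Zlower}
Z^{1/V}\ge\frac{2d-1}\ee\ge\frac d2,\qquad
Z^{1/V}\ge\frac{2d-1}\ee\,\ee^{(\rho+w)/(4d)}\quad\text{if }\rho+w\le2d.
\end{equation}

\subsection{Gaussian domination with insertions}
Set $\|\psi_x\|=2/d$, $\|\phi^{(a)}_x\|=3/\sqrt d$ and $\|\xi_x\|=1$. Extend this multiplicatively to monomials, and then to all elements as a weighted $\ell^1$ norm. This norm is submultiplicative.

From now on, in an edge $e=\{x,y\}$ the site $x$ is even. For an operator $U$ on the one-site algebra, put $B_e^U=\sum_i(Uu_i)_x(u_i)_y$. A \emph{twist} is a product over a finite set of edges, of one of the two types
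\[
\Gamma=\prod_e\exp\sum_\eta\Big(\alpha_e^\eta\,\eta_x-\overline{\alpha_e^\eta}\,\eta_y-\tfrac12|\alpha_e^\eta|^2\Big)
\qquad\text{or}\qquad
\Gamma=\prod_eB_e^{-1}B_e^{U_e},
\]
where $\alpha_e^\eta\in\mathbb C$ and the $U_e$ are contractions.

\begin{theorem}[Key Inequality]\label{thm:key}
For every $F$ and every twist $\Gamma$, we have $|\av{F\,\Gamma}|\le\|F\|$.
\end{theorem}
\begin{proof}
We may assume that $F=\prod_xF_x$ is a monomial. For the second type, apply Lemma \ref{lem:chess} with $T_x(i_1,\dots,i_{2d})=\sigma(F_xu_{i_1}\cdots u_{i_{2d}})$. If $F_x=1$, then $\mathcal Z(T_x)$ is the partition function. If $F_x$ is $\psi$ or $\xi$, it equals one. If $F_x=\phi^{(a)}$, it is the number of perfect matchings, which is at most $(2d)^{V/2}$. The claim follows from \eqref{eq:Zlower} and, for dimers, from the existence of a perfect matching.

For the first type, define $M_{mn}(\alpha)$ by
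\[
\exp\big(tt'+\alpha t-\bar\alpha t'-|\alpha|^2/2\big)=\sum_{m,n\ge0}M_{mn}(\alpha)\frac{t^m\,t'^{\,n}}{\sqrt{m!\,n!}}.
\]
This is the matrix of the Weyl operator $f(t)\mapsto\ee^{\alpha t-|\alpha|^2/2}f(t-\bar\alpha)$, which is unitary on the Bargmann--Fock space. Its restriction to $m,n\le2$ is thus a contraction. Replace $(u_i)$ by the family of products $\phi^m\chi^nv/\sqrt{m!\,n!}$, with $m,n\le2$ and $v\in\{1,\phi^{(2)},\dots,\phi^{(N)}\}$. By \eqref{eq:factor}, the identity matrix still produces $B_e$, so the numbers $\mathcal Z(T_x)$ do not change. The contraction $M(\alpha_e^\phi)\otimes M(\alpha_e^\chi)\otimes\mathrm{Id}$ produces $B_e$ times the factor of $\Gamma$ at $e$. Lemma \ref{lem:chess} applies as before. For dimers, keep the family $(1,\xi)$ and restrict $M(\alpha_e^\xi)$ to $m,n\le1$.
\end{proof}

For a real function $f$ and a complex function $v$, write
\[
\eta(f)=\sum_xf_x\eta_x,\qquad \eta[v]=\sum_{x\text{ even}}v_x\eta_x+\sum_{y\text{ odd}}\bar v_y\eta_y .
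\]
Thus $\eta[f]=\eta(f)$ and $\eta[i(-1)^xf]=i\eta(f)$. If $v=-\Delta h$ and $\alpha_e=h_x-h_y$, then
\begin{equation}\label{eq:flow}
\sum_e(\alpha_e\eta_x-\bar\alpha_e\eta_y)=\eta[v],\qquad
\sum_e|\alpha_e|^2=\frac sV\sum_{k\ne o}\frac{|\hat v(k)|^2}{1-D(k)}.
\end{equation}
Let $m_\eta$ and $m_\eta^*$ be the averages of $\eta_x$ over the even and the odd sites. The \emph{centred field} $\eta^\circ_x$ is $\eta_x-m_\eta$ for even $x$ and $\eta_x-m_\eta^*$ for odd $x$. Finally, put
\[
[f]_L^2=\frac sV{\sum_k}'\frac{|\hat f(k)|^2}{1-|D(k)|}.
\]

\begin{proposition}[Moment bound]\label{prop:moment}
For every $F$, all fields $\eta_1,\dots,\eta_n$ and all real $f_1,\dots,f_n$,
\[
\Big|\Big\langle F\prod_{j=1}^n\eta_j^\circ(f_j)\Big\rangle\Big|\le\ee^{n^2/2}\,\|F\|\prod_{j=1}^n[f_j]_L.
\]
\end{proposition}
\begin{proof}
We have $\eta^\circ(f)=\eta(f^\circ)$, where $f^\circ$ is obtained from $f$ by removing the modes $o$ and $p$. We may assume that no $f_j^\circ$ is identically zero. Let $|t_j|=1/[f_j]_L$. Then $t_j\eta_j^\circ(f_j)=\eta_j[v_j]$, where $v_j=(\re t_j+i(-1)^x\im t_j)f_j^\circ$ has sum zero. Apply \eqref{eq:flow} to the real and imaginary parts of $v_j$. It shows that the corresponding vector $\alpha$ has $\ell^2$ norm at most one. The sum of these $n$ vectors has norm at most $n$, so Theorem \ref{thm:key} gives
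\[
\Big|\Big\langle F\exp\sum_jt_j\eta_j^\circ(f_j)\Big\rangle\Big|\le\ee^{n^2/2}\|F\|.
\]
Cauchy's estimate for the coefficient of $t_1\cdots t_n$ gives the claim.
\end{proof}

\section{Infrared bounds}\label{sec:ir}
\subsection{A two-sided bound and order at positive activity}
Let $b$ be multiplication by a field $\eta$ on the one-site algebra, and put $\kappa_e=B_e^{-1}B_e^{b^*b-bb^*}$. This is the analogue of the contact term in \cite[Section 5.2]{T}.

\begin{lemma}\label{lem:second}
Let $\omega$ be a linear functional with $\omega(1)=1$ and $|\omega(\Gamma)|\le1$ for all twists. Then, for every finitely supported complex $h$,
\[
\re\omega\big(\eta[-\Delta h]^2\big)\le K\sum_{\{x,y\}}|h_x-h_y|^2
\]
with $K=1$. If $\omega(\kappa_e)$ has the same real value for all $e$, one may also take $K$ to be this value.
\end{lemma}
\begin{proof}
Put $\alpha_e=h_x-h_y$ and $\ell_e=\alpha_e\eta_x-\bar\alpha_e\eta_y$. For real $t$, the operator $U_e=\exp(t\alpha_eb-t\bar\alpha_eb^*)$ is unitary. Since $B_e^{bU}=\eta_xB_e^U$ and $B_e^{Ub^*}=\eta_yB_e^U$,
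\[
B_e^{-1}B_e^{U_e}=1+t\ell_e+\tfrac12t^2\big(\ell_e^2-|\alpha_e|^2\kappa_e\big)+O(t^3).
\]
Let $\Gamma_t$ be the product of these factors. The function $\re\omega(\Gamma_t)$ is maximal at $t=0$. Its second derivative there is $\re\omega\big((\sum_e\ell_e)^2-\sum_e|\alpha_e|^2\kappa_e\big)$, which is therefore non-positive. Twists of the first type have the same expansion with $1$ in place of $\kappa_e$.
\end{proof}

Take $\omega=\av\cdot$ and $\eta=\phi$. In the basis $(u_i)$,
\[
b^*b-bb^*=\operatorname{diag}(1,\ w^{-1}-1,\ 0,\dots,0,\ -w^{-1}).
\]
When $N=2$, it follows that $1-\av{\kappa_e}$ is the mean number of directed edges on $e$ in a closed configuration. This number is $(1-\rho\G_L(o))/d$, because $\rho\G_L(o)$ is the density of monomers. Now choose $-\Delta h$ to be $\cos(k\cdot x)$, and then $i(-1)^x\cos(k\cdot x)$. For $k\ne o,p$ we obtain
\begin{equation}\label{eq:ir}
-\frac{Ks}{1+D(k)}\le\hat\G_L(k)\le\frac{Ks}{1-D(k)}.
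\end{equation}
This holds with $K=1$ for all $N$, and with $K=1-(1-\rho\G_L(o))/d$ for $N=2$.

\begin{proposition}\label{prop:bc}
In cases (b) and (c) of \eqref{eq:region}, we have $\liminf_LA_L>0$.
\end{proposition}
\begin{proof}
Closing the walk with one edge gives $dN\G_L(\be_1)=1-\rho\G_L(o)$ \cite[Section 6]{T}. Fourier inversion and symmetry give $\G_L(\be_1)=A_L+V^{-1}\sum_k'D\hat\G_L$. By \eqref{eq:ir},
\[
2dA_L\ge\frac{1-\rho\G_L(o)}w-\frac KV{\sum_k}'\frac{|D|}{1-|D|}.
\]
It is shown in \cite[Section 5]{T} that $\int|D|/(1-|D|)\le h_d$ and $h_3<1.41$. Moreover, $\G_L(o)=\av{\psi_o}\le2/d$. Case (b) follows with $K=1$. In case (c) we have $\rho\G_L(o)\le1/30$, so the lower limit of the right-hand side is at least $\frac{29}{30}-\frac{61}{90}\cdot1.41>0$.
\end{proof}

\subsection{From averages to single sites}
\begin{proposition}\label{prop:point}
Theorem \ref{thm:main}(iii) holds. Moreover, if $\liminf_LA_L>0$, then $\inf_L\min_{x\in\T_L^o}\G_L(x)>0$.
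\end{proposition}
\begin{proof}
\emph{Layer representation.} We first extend a lemma of \cite[Section 5.2]{T} to all $d$, $N$ and $\rho$. Slice the torus in the last direction. Let $W$ be the matrix, in the orthonormal product basis of one layer, of the bilinear form $(F,F')\mapsto\sigma(FF'\prod B_e)$, with the product taken over the edges of the layer. It is real and symmetric. It is invertible, because the form $\sigma(FF')$ is non-degenerate and each $B_e$ is invertible.

Let $Y$ be multiplication by $\phi(f)$, for a real function $f$ on the layer. Then $WY=Y^{\mathsf T}W$. For $0\le t<L$, the correlation between copies of $\phi(f)$ in layers $0$ and $t$ is $Z^{-1}\operatorname{Tr}(YW^tYW^{L-t})$. In an orthonormal eigenbasis of $W$, with eigenvalues $\lambda_i$, we have $\lambda_iY_{ij}=\lambda_jY_{ji}$. If $i\ne j$ and $\tau=\lambda_j/\lambda_i\in[-1,1]$, the terms $(i,j)$ and $(j,i)$ of the trace add up to $\lambda_i^LY_{ji}^2(\tau^{t+1}+\tau^{L-t+1})$. A diagonal term is half of this expression, with $\tau=1$. Adding the results for $f=\cos(q\cdot y)$ and $f=\sin(q\cdot y)$, we get a finite sum
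\begin{equation}\label{eq:layer}
F_q(t):=\sum_y\ee^{-iq\cdot y}\G_L((y,t))=\sum_ja_j\big(\tau_j^{t+1}+\tau_j^{L-t+1}\big),\qquad a_j\ge0,\quad\tau_j\in[-1,1].
\end{equation}
For $|\tau|<1$, the Fourier transform in $t$ of $\tau^{t+1}+\tau^{L-t+1}$ is
\[
(1-\tau^L)(1-\tau^2)\,\frac\tau{1-2\tau\cos\theta+\tau^2}.
\]
For $\tau=1$ it is $2L\mathbf 1_{\theta=0}$, and for $\tau=-1$ it is $-2L\mathbf 1_{\theta=\pi}$. In all cases it is non-decreasing in $\cos\theta$. Hence $\theta\mapsto\hat\G_L(q,\theta)$ has total variation at most $4\max_\theta|\hat\G_L(q,\theta)|$. Since $|1-\ee^{2\pi it/L}|\ge4t/L$ for $1\le t\le L/2$, summation by parts gives, for such $t$,
\begin{equation}\label{eq:abel}
|F_q(t)|\le t^{-1}\max_\theta|\hat\G_L(q,\theta)|.
\end{equation}

\emph{Large distances.} By symmetry we may assume that $x=(y,t)$ with $t=|x|$. We have
\[
\G_L(x)-\overline\G_L(x)=\frac1V{\sum_k}'\ee^{ik\cdot x}\hat\G_L(k),
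\]
and $|\hat\G_L(k)|\le C_d\operatorname{dist}(k,\{o,p\})^{-2}$ by \eqref{eq:ir}. Write $k=(q,\theta)$, and let $\delta(q)$ be the distance from $q$ to $\{(0,\dots,0),(\pi,\dots,\pi)\}$ modulo $2\pi$. By \eqref{eq:abel}, the modes with $\delta(q)>1/t$ contribute at most
\[
\frac{C_d}{tL^{d-1}}\sum_{\delta(q)>1/t}\delta(q)^{-2}\le C_d\frac{\log(1+t)}t.
\]
For the other modes we sum absolute values. Those with $0<\delta(q)\le1/t$ contribute at most $C_dL^{1-d}\sum\delta(q)^{-1}\le C_dt^{2-d}$. Those with $\delta(q)=0$ contribute at most $C_dL^{2-d}$. This proves Theorem \ref{thm:main}(iii).

\emph{Bounded distances.} Suppose that $A_L\ge2a>0$ for all large $L$. By the previous step there is $n$ such that $\G_L(x)\ge a$ for all odd $x$ with $|x|\ge n$ and all large $L$. For odd $t$, each term of \eqref{eq:layer} is at most its value at $t=1$, by convexity. Summing over $q$ gives $\G_L(\be_d)\ge\G_L(t\be_d)$, a case of the site monotonicity of \cite{LT}. Hence $\G_L(\be_d)\ge a$.

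Now let $x$ be odd with $|x|<n$, and fix a cube $\Lambda\ni o,x$ whose side is a power of two. Starting from one edge and using $\av F^2\le\av{F\,\Theta F}$ repeatedly, we obtain $\av{\prod_{z\in\Lambda}\phi_z}\ge a^{|\Lambda|/2}$ for large $L$. The cube has a Hamiltonian cycle. Removing $o$ and $x$ from it leaves paths with an even number of sites, so $\Lambda\setminus\{o,x\}$ has a perfect matching (this is Gomory's argument).

For an edge $e=\{z,z'\}$, the coefficients of $\phi_z\phi_{z'}B_e=\phi_z\phi_{z'}+\psi_z\psi_{z'}$ are at most those of $2B_e$. Thus $\av{F\phi_z\phi_{z'}}\le2\av F$ for every monomial $F$. Removing the matched pairs one at a time gives $\G_L(x)\ge(a/2)^{|\Lambda|/2}$.

Finitely many values of $L$ remain. For these $\G_L(x)>0$, since a Hamiltonian cycle of $\T_L$ can be split into a walk from $o$ to $x$ and double edges.
\end{proof}

\subsection{The infrared bound at a fixed value of the order parameter}\label{sec:pure}
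Consider polynomials $F$ in the site variables on $\Z^d$ and in symbols $m_\eta,m_\eta^*$, which are given the norm $\|\eta_o\|$. For large $L$, such a polynomial defines an element on $\T_L$ of norm at most $\|F\|$. Every sequence $L\to\infty$ thus has a subsequence along which $\av F_\infty=\lim\av F$ exists for all $F$. Fix such a subsequence.

The limit is invariant under lattice symmetries, where a symmetry which exchanges the sublattices also exchanges $m_\eta$ and $m_\eta^*$. It satisfies Theorem \ref{thm:key}. It also satisfies Proposition \ref{prop:moment} for finitely supported $f_j$, with $[f]_L^2$ replaced by $[f]^2=s\int|\hat f|^2/(1-|D|)$.

\begin{lemma}\label{lem:rp}
If all the site variables of $F$ lie on one side of the plane of $\Theta$, then $\av{F\,\Theta F}_\infty\ge0$.
\end{lemma}
\begin{proof}
On $\T_L$, replace each $m_\eta$ or $m_\eta^*$ in $F$ by the corresponding average over the half torus which contains the site variables. The expectation is then non-negative. Each replacement adds a term $\eta^\circ(f)$ with $\sum_xf_x^2=4/V$, so that $[f]_L^2\le C_dL^{2-d}$. All other factors have bounded norm. By Proposition \ref{prop:moment} with $n=1$, the error tends to zero.
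\end{proof}

Fix one field $\eta_0$, and write $m=m_{\eta_0}$. If $P$ is a polynomial in $m$ and $m^*$, then $\av{P\,\Theta P}_\infty\ge0$ and $|\av P_\infty|\le\|P\|$. A positive definite complex moment sequence of at most exponential growth comes from a compactly supported measure \cite[Chapter 4, \S2]{BCR}. So there is a compactly supported probability measure $\nu$ on $\mathbb C$ with $\av P_\infty=\int P(\zeta,\bar\zeta)\,d\nu(\zeta)$.

Any $F$ lies on one side of some plane. Lemma \ref{lem:rp} and the Cauchy--Schwarz inequality then give $|\av{FP}_\infty|\le\|F\|\,\|P\|_{L^2(\nu)}$. Hence there is a function $\zeta\mapsto\av F_\zeta$ in $L^2(\nu)$ such that
\[
\av{FP}_\infty=\int\av F_\zeta\,P(\zeta,\bar\zeta)\,d\nu(\zeta)\qquad\text{for all }P.
\]
We choose these functions on a countable basis and extend linearly. For almost every $\zeta$, the functional $\av\cdot_\zeta$ is normalised, is invariant under the symmetries which preserve parity, and treats $m,m^*$ as the numbers $\zeta,\bar\zeta$. By translation invariance on the torus, $\av{(\eta_0)_x}_\zeta$ equals $\zeta$ at even sites and $\bar\zeta$ at odd sites.

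For dimers, $\av F=\sum_{y\sim x}\av{F\xi_x\xi_y}$ for every monomial $F$ which does not involve $x$. On $\T_L$, the monomials of $P$ which do involve $x$ have total norm $O(1/V)$. By the symmetries fixing $x$, it follows that
\begin{equation}\label{eq:edge}
\av{\xi_x\xi_y}_\zeta=s\qquad\text{for $x\sim y$ and almost every $\zeta$.}
\end{equation}

\begin{proposition}\label{prop:pure}
For $\nu$-almost every $\zeta$, every field $\eta$ and every finitely supported complex $v$,
\[
\re\av{\eta^\circ[v]^2}_\zeta\le Ks\int\frac{|\hat v|^2}{1-D},
\]
where $K=1$ for lattice permutations and $K=1-2s$ for dimers.
\end{proposition}
\begin{proof}
Let $\int|P|^2d\nu=1$, and put $\omega(F)=\av{F\,P\,\Theta P}_\infty$. This functional is normalised, and it is reflection positive by Lemma \ref{lem:rp}. Let $\mathcal S$ be the supremum of $|\omega(\Gamma)|$ over all twists. By Theorem \ref{thm:key}, $\mathcal S\le\|P\|^2<\infty$.

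Given $\Gamma$, choose a plane with $\Gamma$ on one side. Reflection replaces $\alpha$ by $-\alpha$ and $U$ by $U^*$, so $\Gamma\,\Theta\Gamma$ is again a twist. Since $|\omega(\Gamma)|^2\le\omega(\Gamma\,\Theta\Gamma)$, we have $\mathcal S^2\le\mathcal S$. Thus $\mathcal S\le1$, and Lemma \ref{lem:second} applies to $\omega$. For dimers $\kappa_e=1-2\xi_x\xi_y$, so $\omega(\kappa_e)=1-2s$ by \eqref{eq:edge}.

Suppose that $\hat v$ is $1-D^2$ times a trigonometric polynomial. Then $v=-\Delta h$ with $h$ finitely supported. Also $v$ has sum zero on each sublattice, so $\eta^\circ[v]=\eta[v]$. The claimed inequality therefore holds for $\omega$ and such $v$.

These $v$ are dense in the norm $[\,\cdot\,]$. Indeed, for any finitely supported $v$, the function $\hat v/(1-D^2)$ belongs to $L^2((1-D^2)dk)$, where trigonometric polynomials are dense. Both sides of the inequality are continuous in this norm, by Proposition \ref{prop:moment}. So it holds for $\omega$ and all $v$.

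The functions $|P|^2$ approximate uniformly every non-negative continuous function on the support of $\nu$. Hence, for each $v$, the inequality holds for almost every $\zeta$. Taking $v$ with rational real and imaginary parts, and using continuity, gives a single null set for all $v$.
\end{proof}

\section{Proof of Theorems \ref{thm:dimer}(ii), \ref{thm:target} and \ref{thm:main}}\label{sec:proofs}
\subsection{Long-range order up to the phase boundary}\label{sec:high}
\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By Propositions \ref{prop:bc} and \ref{prop:point}, it remains to prove that $\liminf A_L>0$ in case (a). Assume that $\rho+w\le2d-C_0\sqrt d$ and that $A_L\to0$ along a sequence. Construct $\av\cdot_\infty$ along a subsequence of it. No constant below depends on $C_0$. Since $d\ge C_0^2/4$, we may assume that $d$ exceeds any given absolute constant.

We have $\av{m_\phi m_\phi^*}_\infty=\lim A_L=0$. By Lemma \ref{lem:rp} and the Cauchy--Schwarz inequality, $\av\cdot_\infty$ vanishes on all multiples of $m_\phi$ and $m_\phi^*$. We may therefore identify $\phi$ with $\phi^\circ$. Let $n_x$ be the indicator function of the neighbours of $x$. Then $\Phi_x=\phi^\circ(n_x)$, and by \eqref{eq:rw},
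\begin{equation}\label{eq:nx}
[n_x]^2=2d\int\frac{D^2}{1-|D|}\le4dI_1\le C.
\end{equation}
Put $g=s(1+r)$. By \eqref{eq:ir}, $\av{\psi_o}_\infty=\av{(\phi_o^\circ)^2}_\infty\le g$. For $y\sim o$, symmetry gives
\[
\av{\Phi_o\Phi_y}=4d^2\Big(A_L+\frac1V{\sum_k}'D^3\hat\G_L\Big).
\]
Using \eqref{eq:ir} again, we find
\begin{equation}\label{eq:three}
\av{\Phi_o\Phi_y}_\infty\le2d\int\frac{|D|^3}{1-|D|}\le4d\sqrt{I_1I_2}\le Cd^{-1/2}.
\end{equation}

\emph{Step 1: $N\ge2$ and $\rho+w\ge cd$.} By \eqref{eq:SD}, \eqref{eq:nx} and Proposition \ref{prop:moment}, we have $1\le\rho g+Cw/d$. That is,
\[
2d\le(1+r)\rho+Cw.
\]
This implies $\rho+w\ge cd$. If $N=1$, it also implies $\rho\ge2d-C$, which is false for large $C_0$.

We can now apply Section \ref{sec:pure} with $\eta_0=\chi$. Put $m_\psi=m_\chi/\sqrt{w-1/2}$, and define $m_\psi^*$ in the same way. Under $\av\cdot_\zeta$, the symbol $m_\psi$ takes the value $\mu=\av{\psi_o}_\zeta$. Proposition \ref{prop:pure}, with $\eta=\phi$, $v=t\delta_o$ and $|t|=1$, gives $\re(t^2\mu)\le g$. Hence
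\begin{equation}\label{eq:mu}
|\mu|\le g\qquad\nu\text{-almost everywhere.}
\end{equation}
For $y\sim o$, define
\[
\widetilde R_o=\rho+2dw\,m_\psi^*,\qquad\widetilde R_y=\rho+2dw\,m_\psi,\qquad Q=\widetilde R_o\widetilde R_y.
\]
As a function of $\zeta$, we have $Q=|\rho+2dw\mu|^2$. Since $1\le w\le2d-\rho$, for $x\in\{o,y\}$ we have
\begin{equation}\label{eq:R}
\|R_x\|,\ \|\widetilde R_x\|\le8d,\qquad R_x-\widetilde R_x=\lambda\,\chi^\circ(n_x),\qquad\lambda=\frac w{\sqrt{w-1/2}}\le2\sqrt d.
\end{equation}
Proposition \ref{prop:moment} thus gives, for $j=0,1$,
\begin{equation}\label{eq:short}
\Big|\av{Q^j\psi_oR_o}_\infty-\int Q^j\mu\,(\rho+2dw\bar\mu)\,d\nu\Big|\le Cd^{2j-1/2}.
\end{equation}

\emph{Step 2: $\int Q\,d\nu\ge cd^2$.} The quantity $1-\av{\psi_oR_o}$ is the probability that $o$ lies on a loop in a closed configuration. Apply Lemma \ref{lem:chess}, keeping in $T_o$ only the entries with two labels of the form $\phi^{(a)}$. It bounds this probability by $(Z_{\rm loop}/Z)^{1/V}$, where $Z_{\rm loop}$ is the weight of the closed configurations made of loops only. By Lemma \ref{lem:loops} in the Appendix, \eqref{eq:Zlower} and Step 1, the upper limit of this ratio is at most $1-c$ when $d$ is large. With \eqref{eq:mu} and \eqref{eq:short}, we get
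\[
c\le\av{\psi_oR_o}_\infty\le g\Big(\int Q\,d\nu\Big)^{1/2}+Cd^{-1/2}.
\]
The claim follows, since $g\le C/d$.

\emph{Step 3: opening a loop.} Let $F$ be a product of variables $\psi_z$ with $z\ne o$. Then
\[
\av F=\av{F\psi_oR_o}+w\sum_{y\sim o}\av{F\psi_o\psi_y\Phi_o\Phi_y}.
\]
Indeed, the first term counts the configurations in which $o$ is a monomer or belongs to a double edge. Otherwise $o$ lies on a directed loop, of weight $w$, with a successor $y$. Deleting $o$ and $y$ leaves a walk from a neighbour of $y$ to a neighbour of $o$, and this correspondence is bijective.

The monomials of $Q$ which involve $o$ have total norm $O(1/V)$. So in the limit,
\begin{equation}\label{eq:open}
\av{Q(1-\psi_oR_o)}_\infty=w\sum_{y\sim o}\av{Q\psi_o\psi_y\Phi_o\Phi_y}_\infty.
\end{equation}
Write $R_oR_y-Q=(R_o-\widetilde R_o)R_y+\widetilde R_o(R_y-\widetilde R_y)$. By \eqref{eq:nx}, \eqref{eq:R} and Proposition \ref{prop:moment} with $n=3$,
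\[
\big|\av{(R_oR_y-Q)\psi_o\psi_y\Phi_o\Phi_y}_\infty\big|\le C\sqrt d\cdot d\cdot d^{-2}=Cd^{-1/2}.
\]
Two applications of the inequality in \eqref{eq:SD}, followed by \eqref{eq:three}, give
\[
\av{R_oR_y\psi_o\psi_y\Phi_o\Phi_y}_\infty\le\av{\Phi_o\Phi_y}_\infty\le Cd^{-1/2}.
\]
Since $2dw\le4d^2$, the right-hand side of \eqref{eq:open} is at most $Cd^{3/2}$.

\emph{Step 4: conclusion.} By \eqref{eq:mu} and \eqref{eq:short}, the left-hand side of \eqref{eq:open} is at least $\gamma\int Q\,d\nu-Cd^{3/2}$, where
\[
\gamma=1-g(\rho+2dwg)\ge1-(1+r)^2\,\frac{\rho+w}{2d}\ge\frac{C_0}{2\sqrt d}-\frac Cd.
\]
Steps 2 and 3 then give $\gamma\le C/\sqrt d$. This is a contradiction if $C_0$ is a large enough absolute constant.
\end{proof}

\subsection{Exponential decay and the target point}
\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
For a self-avoiding walk $\gamma$ from $o$, put $\psi_\gamma=\prod_{z\in\gamma}\psi_z$. Then $\G_L(x)$ is the sum of $\av{\psi_\gamma}$ over the walks which end at $x$. Let $a_n$ be the sum of $\av{\psi_\gamma}$ over the walks with $n$ sites. Theorem \ref{thm:key} gives $a_n\le4^n$.

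If $n\ge2$, the last site of $\gamma$ has at most $2d-1$ neighbours $y\notin\gamma$. For each of them, $\av{\psi_\gamma}\ge\av{\psi_\gamma\psi_yR_y}$ by \eqref{eq:SD}. Summing over $\gamma$ and $y$ gives
\[
(2d-1)a_n\ge\rho\,a_{n+1}+w\,a_{n+2}.
\]
Choose $t>1$ such that $\delta=\rho/t+w/t^2-(2d-1)>0$. Multiply by $t^n$ and sum over $n\ge2$; only finitely many terms are non-zero. We obtain
\[
\delta\sum_{n\ge4}a_nt^n\le(2d-1)(a_2t^2+a_3t^3).
\]
Thus $\sum_na_nt^n$ is bounded uniformly in $L$. A walk which ends at $x$ has more than $|x|$ sites, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:target}]
The law of $X$ is proportional to $\G_L$. The function $\overline\G_L$ is constant on each sublattice and has the same sum as $\G_L$. By Theorem \ref{thm:main}(i), this sum is at least $c(d,N,\rho)V$. By Theorem \ref{thm:main}(iii) and the bound $\G_L\le9/d$ from Theorem \ref{thm:key},
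\[
\sum_x|\G_L(x)-\overline\G_L(x)|\le C_dVL^{-1}\log L.
\]
This proves the first claim. If $\rho=0$, the walk has an even number of sites, so $\G_L$ vanishes on the even sublattice.
\end{proof}

\subsection{The expansion for dimers}
\begin{proof}[Proof of Theorem \ref{thm:dimer}(ii)]
Apply Section \ref{sec:pure} to the dimer model, along any convergent subsequence, and put $K=1-2s$. Fix $\zeta=|\zeta|\ee^{i\vartheta}$ outside the exceptional null set. Let $\tilde\xi_x$ be $\ee^{-i\vartheta}\xi_x^\circ$ at even sites and $\ee^{i\vartheta}\xi_x^\circ$ at odd sites. Define
\[
S(x)=\tfrac12\re\av{\tilde\xi_o\tilde\xi_x+\tilde\xi_{\be_1}\tilde\xi_{\be_1+x}}_\zeta .
\]
This function is invariant under the lattice symmetries which fix $o$. For odd $x$ the two terms are equal, by an even translation and an inversion. Using $\xi^2=0$ and \eqref{eq:edge}, we find
\begin{equation}\label{eq:S}
S(o)=-|\zeta|^2,\qquad S(\be_1)=s-|\zeta|^2,\qquad S(x)=\re\av{\xi_o\xi_x}_\zeta-|\zeta|^2\quad\text{for odd }x.
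\end{equation}
Let $f$ be real and finitely supported. Apply Proposition \ref{prop:pure} with $v=\ee^{-i\vartheta}f$ and with $v=i\ee^{-i\vartheta}(-1)^xf$. Averaging over $f$ and its translate by $\be_1$ gives
\[
-Ks\int\frac{|\hat f|^2}{1+D}\le\sum_{x,y}f_xf_yS(y-x)\le Ks\int\frac{|\hat f|^2}{1-D}.
\]
By Bochner's theorem, there is therefore a function $H$ such that
\[
S(x)=s\int\ee^{ik\cdot x}\Big(H-\frac K{1+D}\Big),\qquad 0\le H\le\frac2{1-D^2}.
\]
By \eqref{eq:S}, we have $S(\be_1)-S(o)=s$ and $|\zeta|^2=s-S(\be_1)$. With \eqref{eq:rw}, these identities become
\begin{equation}\label{eq:sumrule}
\int(1-D)H=K(1+2r)-1=O(s^2),\qquad|\zeta|^2=s\Big(1-Kr-\int DH\Big).
\end{equation}
The first identity shows that the integral of $H$ over $\{|D|\le s^{1/3}\}$ is $O(s^2)$. Its integral over the complement is at most $2s^{-14/3}I_7=O(s^{7/3})$. Hence $\int H=O(s^2)$ and $\int|D|H=O(s^{7/3})$. Since $Kr=s+s^2+O(s^3)$, we conclude that
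\begin{equation}\label{eq:zeta}
|\zeta|^2=s-s^2-s^3+O(s^{10/3}).
\end{equation}

Next let $x$ be odd and not adjacent to $o$. Then $-\int\ee^{ik\cdot x}/(1+D)$ is the expected number of visits of simple random walk to $x$. It is at most $6s^3+\sum_{n\ge4}\int|D|^n\le6s^3+2I_2$. Hence $S(x)=O(s^3)$, and $\re\av{\xi_o\xi_x}_\zeta=s-s^2+O(s^3)$.

All the implied constants are absolute. We now integrate with respect to $\nu$. Along the subsequence, $\overline\Xi_L=\av{mm^*}$ converges to $\int|\zeta|^2d\nu$, which has the expansion \eqref{eq:zeta}. Likewise, $\Xi_L(x)$ converges to $s-s^2+O(s^3)$ for each fixed $x$ as above. The subsequence was arbitrary, so the first estimate of the theorem follows.

Suppose that the second estimate, with a large enough $C$, failed at sites $x_L$ for infinitely many $L$. Along a subsequence, either $x_L$ is constant or $|x_L|\to\infty$. The first case has just been excluded. The second is excluded by the first estimate and Theorem \ref{thm:dimer}(i).
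\end{proof}

\section{Appendix}
The steps of a closed walk on $\Z^d$ can be grouped in opposite pairs. The number of closed walks of length $2n$ from $o$ is therefore at most
\begin{equation}\label{eq:closed}
(2n-1)!!\,(2d)^n\le(2nd)^n.
\end{equation}

\begin{proof}[Proof of \eqref{eq:rw}]
For $d=3,4$ it suffices that $I_n$ is finite. Let $d\ge5$. By \eqref{eq:closed}, $\int D^{4n}\le C(n)s^{2n}$. By convexity, $\int(1-D^2)^{-2}\le\int(1-D)^{-2}$. The function $D$ is the average of its five-dimensional analogues over all choices of five coordinates. By Jensen's inequality, the last integral is thus at most its value for $d=5$, which is finite. The Cauchy--Schwarz inequality now gives the bound on $I_n$. Finally, $r=\int D^2+\int D^4+I_3$, with $\int D^2=s$ and $\int D^4=3s^2-3s^3$.
\end{proof}

\begin{lemma}\label{lem:loops}
As $d\to\infty$, uniformly in $1\le w\le2d$, we have $\limsup_LZ_{\rm loop}^{1/V}\le(1+o(1))\,2d/\ee$.
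\end{lemma}
\begin{proof}
Bregman's theorem \cite{Bregman} states that a $0$--$1$ matrix with row sums $d_i\ge1$ has permanent at most $\prod_i(d_i!)^{1/d_i}$. So a set of $n$ sites has at most $\beta^n$ covers by directed loops, where $\beta=((2d)!)^{1/(2d)}$. We have $2d/\ee\le\beta\le(1+o(1))2d/\ee$.

Call a loop short if its length is at most $2\sqrt d$, and let $L>2\sqrt d$. A configuration has at most $V/(2\sqrt d)$ loops which are not short. Summing over the family of short loops, and then using \eqref{eq:closed}, we get
\[
Z_{\rm loop}\le w^{V/(2\sqrt d)}\beta^V\prod_{\gamma\text{ short}}\big(1+w\beta^{-|\gamma|}\big)
\le\beta^V\exp\Big(\frac{V\log(2d)}{2\sqrt d}+2dV\sum_{2\le n\le\sqrt d}\Big(\frac{\ee^2n}{2d}\Big)^n\Big).
\]
In the last sum, the term $n=2$ is $O(d^{-2})$ and the other terms add up to $O(d^{-3/2})$. The claim follows.
\end{proof}

\end{document}
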